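\documentclass{amsproc}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CA}{{\mathcal A}}
\newcommand{\CQ}{{\mathcal Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ch}{\mathsf{c}}
\newcommand{\Zann}{Z^{\mathrm{ann}}}
\newcommand{\Zrat}{Z^{\mathrm{rat}}}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\av}{av}

\begin{document}

\title[Configuration space integrals and the Kricker lift]{The equivariant configuration space invariant of knots\\ is the Kricker lift of the Kontsevich integral}
\author{Claude}
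\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a null-homologous knot in a rational homology sphere. Lescop associated with $K$ a series $\tilde z(K)$ of equivariant intersection numbers in configuration spaces, and conjectured that it is equivalent to Kricker's rational lift of the Kontsevich integral.

We prove that $\exp\tilde z(K)$ is equal to this lift in all degrees, when the lift is normalised by closing tangles in a solid torus rather than in the plane. The conjecture follows, and so does the identification of the equivariant cube of the linking pairing with the two-loop polynomial.

The proof rests on a Dehn surgery formula for configuration space integrals. We also show that the Bott--Taubes anomaly and the framing anomaly are concentrated in degree one, and that the Kontsevich--Kuperberg--Thurston invariant of rational homology spheres is the LMO invariant.
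\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Perturbative Chern--Simons theory has given rise to two families of invariants. The first one is built from the Kontsevich integral $Z_K$ by surgery. It contains the LMO invariant \cite{LMO,Aa} and the rational lift $\Zrat$ of Kricker and Garoufalidis \cite{Kr,GK1}, which Moussard extended to null-homologous knots in rational homology spheres \cite{M2}. The second one is built from configuration spaces. It contains the Bott--Taubes series of links \cite{BT}, the Kontsevich--Kuperberg--Thurston invariant $Z_{KKT}$ \cite{Ko,KT,Lconst}, and Lescop's equivariant series $\tilde z=\sum_{n\geq1}\tilde z_n$ \cite{L1}, whose first term is the equivariant cube $\CQ$ of the linking pairing.

Lescop conjectured that $\tilde z$ and $\Zrat$ distinguish the same knots among those with a given equivariant linking pairing, and suggested that $\CQ$ might be the two-loop polynomial itself \cite{L1,L3}. The equivalence is known for knots with trivial Alexander polynomial \cite{GR,L3,M1}. Audoux and Moussard showed in general that the two invariants induce the same map on the graded space of the relevant finite type theory, and left the conjecture open \cite{AM}. In the same way, $Z_{KKT}$ and the LMO invariant have been compared through their universality, which does not give an equality.

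For links in $\RR^3$, Poirier reduced the equality of the two constructions to the vanishing of the anomaly $\alpha$ in degrees greater than one \cite{Po}. This vanishing is known up to degree $6$ \cite{Lsurv}. A general proof was announced in \cite{Ya}, but the later account \cite{Lsurv} treats the question as open.

\subsection{Introduction to the results}

Let $K$ be an oriented null-homologous knot in a rational homology sphere $N$. Let $\Delta$ be its Alexander polynomial and $\delta$ the annihilator of its Alexander module. We write $\tilde z(K)$ and $\CQ(K)$ for the invariants that \cite{L1} assigns to the $0$-surgery on $K$ with its framed core. The invariant $\Zann$ below is Kricker's invariant in the annular normalisation of Subsection~\ref{subkri}.

\begin{theorem}\label{thmmain}
For every such $K$, we have $\exp\tilde z(K)=\Zann(K)$ in the space $\prod_n\CA_n^h(\delta)$ of beaded diagrams of \cite{L1}.
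\end{theorem}

See Remark~\ref{remloop} for a comment on the definition of $\tilde z$.

\begin{corollary}\label{corequiv}
Two knots with the same Alexander polynomial have the same $\tilde z$ if and only if they have the same $\Zrat$. Moreover $\CQ(K)=\psi(\Zrat_1(K))$, where $\psi$ is the symmetrisation map of \cite[Section 2.1]{L1}. In other words, $\Delta(x)\Delta(y)\Delta(z)\CQ(K)$ is the two-loop polynomial of $K$.
\end{corollary}

The definition of $\tilde z$ involves a framing correction $\frac{p_1(\tau)}4\xi$, where $\xi=\sum_n\xi_n$ is the constant of \cite[Section 1.6]{Lconst}.

\begin{theorem}\label{thmanom}
For $n>1$, we have $\alpha_n=0$ and $\xi_n=0$. In particular, the Bott--Taubes series of a zero-framed link of $\RR^3$ is its Kontsevich integral.
\end{theorem}

\begin{theorem}\label{thmkkt}
For every rational homology sphere $N$, $Z_{KKT}(N)$ is the LMO invariant of $N$, normalised as the {\AA}rhus integral.
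\end{theorem}

Section~\ref{secint} extends Lescop's integrals to links in knot exteriors. Section~\ref{sectorus} computes them in the solid torus. In Section~\ref{secsurg}, we insert long necks around the components of a surgery link and construct propagators that are translation invariant along the necks. Each configuration then splits into a part inside the necks and a part outside, and surgery becomes a formal Gaussian integration. This leaves one unknown universal series, which is determined by blowing down an unknot.

Several ideas come from elsewhere. Propagators that factor on products of distant regions are the basis of the splitting formulae of \cite{KT,Lsplit,L3}, and a general perturbative gluing formalism is developed in \cite{CMR}. Lemma~\ref{lemend} and the genericity argument in Proposition~\ref{proptorus} adapt a translation argument of \cite{L1}. Lemma~\ref{lemgauss} is a form of the non-renormalisation identity conjectured by Gaiotto, Kulp and Wu \cite{GKW} and proved by Balduf and Gaiotto \cite{BG}, which generalises a vanishing lemma of Kontsevich; see also \cite{WW,BH}. We include a short proof and apply it to $\alpha$. Our statement on $\xi$ is close to the description by Khoroshkin and Willwacher of the action of $SO(3)$ on the little discs operad \cite{KW}.

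\subsection{Conventions}

Orientations are those of \cite{L1,Lbook}. We set $\Lambda=\RR[t^{\pm1}]$ and $R=\Lambda[1/\Delta]$, with the involution $\bar t=t^{-1}$. For both invariants, beads are read as in \cite{L3}: an edge from a curve $J_1$ to a curve $J_2$ corresponds to the equivariant linking number $lk_e(J_1,J_2)$. (The beads of \cite{L1} are the conjugate ones.) On a space of pairs $(x,x')$, a prime marks functions and forms of the second point. The Casson--Walker invariant $\lambda$ is normalised as in \cite{L1}.

\subsection{On the target spaces}

Let $\CA$ be the graded completion of the space of trivalent diagrams with beads in $R$, modulo the relations of \cite[Section 2.1]{L1}. The degree of a diagram is half its number of vertices, and $\theta$ is the unbeaded theta graph.

For a link $L$ with a base point on each component, $\CA(L)$ is the similar space of diagrams that may have univalent vertices on the intervals obtained by cutting $L$ at the base points. We add the STU relation, and there is no holonomy relation at univalent vertices. An unbeaded diagram on an interval can be inserted anywhere in a component, and we denote this insertion by $\#$. Let $\ch$ be the isolated chord and $\nu$ the Kontsevich integral of the unknot. The inverse $\sigma$ of the symmetrisation map replaces the interval $L_i$ by unordered legs labelled $y_i$. It is an isomorphism of coalgebras, for the coproduct that distributes the connected components of a graph \cite{GK1}. For a link $L\cup J$, we apply $\sigma$ along $L$ only.

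A \emph{strut} is an edge between two $y$-legs. For a Hermitian matrix $W$ invertible over $R$, let $e^{W/2}$ be the exponential, for the disjoint union $\sqcup$, of half the sum of the struts from $y_i$ to $y_j$ beaded by $W_{ij}$. If $P$ has no struts, $\langle P\rangle_W$ is the sum of all the ways of joining the $y$-legs of $P$ in pairs, by edges beaded by $-(W^{-1})_{ij}$. In the result, the intervals of $J$ are closed into circles. For $Z\in\CA(L\cup J)$, set
$$\int_WZ=\big\langle\text{strutless part of }e^{-W/2}\sqcup\sigma Z\big\rangle_W.$$
This is linear in $Z$, and its part of degree $\le n$ depends only on the part of $Z$ of degree $\leq4n$. We call $Z$ \emph{$W$-Gaussian} if it is group-like and $e^{-W/2}\sqcup\sigma Z$ has no struts. In this case $\int_W$ is the formal Gaussian integral of \cite{Aa,GK1}.

Let $D$ be a series of diagrams with one additional free leg $*$. We say that $D$ is \emph{tangent} to a group-like $Z$ if its coproduct is $D\otimes Z+Z\otimes D$. Let $\beta_i(D)$ be the difference of the two series obtained by attaching $*$ at the beginning and at the end of $L_i$. The next lemma is the integration by parts of \cite{Aa}.

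\begin{lemma}\label{lemparts}
{\rm(1)} Let $P$ be a strutless series with an additional leg $\partial_i$, which is not joined by an edge to a $y$-leg. Then the sum of all the ways of gluing $\partial_i$ to a $y_i$-leg of $e^{W/2}\sqcup P$ has zero integral.

{\rm(2)} If $D$ is tangent to a $W$-Gaussian element $Z$, then $\int_W\beta_i(D)=0$.
\end{lemma}

\begin{proof}
If $\partial_i$ is glued to a strut whose other end is then joined to a $y_k$-leg of $P$, the resulting bead is $-\sum_jW_{ij}(W^{-1})_{jk}=-\delta_{ik}$. These terms cancel those where $\partial_i$ is glued directly to $P$. This proves (1).

In (2), $\sigma D=C\sqcup\sigma Z$ for a series $C$ of connected diagrams containing $*$. By STU, $\beta_i$ grafts $*$ onto each leg of $L_i$ in turn, and this operation commutes with $\sigma$. Replace $*$ by a fork with legs $y_i$ and $\partial_i$, and apply (1). The extra term, where the fork is closed on itself, vanishes by AS.
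\end{proof}

\subsection{On the Kricker lift}\label{subkri}

Let $V=\CC\times\RR/\ZZ$, with coordinates $(w,z)$, be the complement of the unknot, the vertical circles being meridians. The complement of $K$ is obtained by surgery on a framed link $L\subset\{|w|<1/8\}\subset V$ with null-homotopic components. We denote it by $V_L$. Choose lifts of the components to $\tilde V=\CC\times\RR$. Their equivariant linking matrix $W$ presents the Alexander module, so it is invertible over $R$ \cite{GK1,M2}.

Present $L$ as the closure of a framed q-tangle $T$ with the same top and bottom word and without closed components, by cutting $V$ along a horizontal plane. Put the base points on this plane. The map $\cl$ sends a diagram on $T$ to the same diagram on $L$, where each leg is beaded by the power of $t$ that records the lift of $L_i$ on which it lies. Let $\nu^L\#$ denote the insertion of $\nu$ in each component of $L$. Set
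\begin{equation}\label{eqann}
\Zann(K)=c_+^{-\sigma_+}c_-^{-\sigma_-}\int_W\nu^L\#\cl Z_K(T).
\end{equation}
Here $(\sigma_+,\sigma_-)$ is the signature of $W(1)$, and $c_\pm=\int_{\pm1}\nu\#Z_K(U_\pm)$ for the $(\pm1)$-framed unknot $U_\pm$. Recall that $c_+/c_-=\exp(-\theta/8)$ \cite{BL}.

The diagrammatic part $\Zrat$ of the invariant of \cite{GK1} is given by the same formula, except that $T$ is closed by nested caps and cups in the plane. This inserts a cabled copy of $\nu$ along the cut. The effect of such an insertion is the twisting of \cite[Section 4]{GK2}:
\begin{equation}\label{eqtwist}
\Zrat(K)=\Big\langle\sigma\nu,\ \exp\big(-\tfrac12\tr\log(W(t)^{-1}W(te^h))\big)\sqcup\Zann(K)_{|t\to te^h}\Big\rangle.
\end{equation}
In this formula $h$ is a leg grafted on an edge, $\tr$ closes a line into a circle, and the bracket glues all the legs of $\sigma\nu$ to all the $h$-legs. Indeed, the inserted element is the pairing of $\sigma\nu$ with a bead $e^h$ on each strand, and \eqref{eqtwist} is the formula for a change of covariance in a Gaussian integral. It uses nothing but the invertibility of $W$.

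The term $\tr\log$ is additive under products of matrices, and it vanishes for elementary and constant matrices. Since $R$ is Euclidean, it depends only on $\Delta$. As $\sigma\nu$ is an exponential of even wheels, \eqref{eqtwist} adds to $\Zann$ terms that raise the degree by at least two. Thus $\Zrat$ is the image of $\Zann$ under an invertible linear map that depends only on $\Delta$, and $\Zrat_1=\Zann_1$. Since $\CQ=\psi(\tilde z_1)$, Corollary~\ref{corequiv} follows from Theorem~\ref{thmmain}.

\section{Configuration space integrals in knot exteriors}\label{secint}

\subsection{On propagators}

Let $E$ be $V$ or $V_L$. It contains the \emph{end} $\{|w|\geq1/8\}\times\RR/\ZZ$. Let $r\colon E\to\RR$ be a smooth function that is constant outside the end, is a nondecreasing function of $|w|$ on the end, and equals $|w|$ for $|w|\geq1/4$. Let $f\colon E\to\RR/\ZZ$ be equal to $z$ on the end. It lifts to $\tilde f\colon\tilde E\to\RR$ on the infinite cyclic covering, whose group is generated by $\theta_E$. Fix $\varepsilon<1/20$ and a smooth $\chi\colon\RR\to[0,1]$ equal to $0$ below $-2\varepsilon$ and to $1$ above $-\varepsilon$. For $x,x'\in\tilde E$ with $\max(r,r')\geq1/2$, set
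$$\Pi(x,x')=\big(\chi(r'-r)w'-\chi(r-r')w,\ \tilde f'-\tilde f\big)\in\CC\times\RR.$$
The direction of $\Pi$ is the map $\pi$ of \cite[Section 1.8]{L1}.

A \emph{model} is a closed $2$-form $\varpi$ on $\RR^3$ blown up at the origin, odd under $x\mapsto-x$ and with integral one on the spheres, which outside the ball of radius $1/2$ is pulled back from a form on $S^2$ that vanishes near the poles.

Let $C_2(E)$ be $E^2$ blown up along its diagonal. Its boundary is the unit tangent bundle $ST(E)$. An \emph{equivariant form} is a form with coefficients in $R$ on the covering of $C_2(E)$ induced by $\tilde E^2$, which is multiplied by $t$ under $(\theta_E\times1)^*$ and by $t^{-1}$ under $(1\times\theta_E)^*$. We restrict such forms to $ST(E)$ along the diagonal of $\tilde E^2$. We abbreviate the locally finite sum $\sum_kt^k(1\times\theta_E^k)^*\Pi^*\varpi$ to $\Pi^*\varpi$. Let $\iota$ exchange the two points.

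\begin{definition}
A \emph{propagator} is a closed equivariant $2$-form $\omega$ such that
\begin{itemize}
\item $\iota^*\omega=-\bar\omega$;
\item $\omega=\Pi^*\varpi$ where $\max(r,r')\geq2$, for some $f$ and some model $\varpi$;
\item $\omega_{|ST(E)}=\eta+\kappa$, where $\eta$ is a real closed odd form with integral one on the fibres, and $\kappa=-\bar\kappa$ is pulled back from $E$.
\end{itemize}
It is \emph{metric} if $\eta$ is the angular form \cite{BC} of a metric connection on $TE$ that is Euclidean for $r\ge2$. This is the image under the Chern--Weil map of the $SO(3)$-equivariant extension of the homogeneous volume-one form $\omega_{S^2}$. It is a \emph{$\tau$-propagator} if $\eta$ is the pull-back of the boundary value of $\varpi$ by a trivialisation $\tau$ of $TE$ that is standard on the end.
\end{definition}

A $\tau$-propagator whose model has boundary value $\omega_{S^2}$ is metric. By Stokes' theorem, the integral of a propagator over the product of two curves of $\tilde E$ with disjoint projections is their equivariant linking number.

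\begin{lemma}\label{lemexist}
Any $(f,\varpi,\eta)$ that agree where $r\geq2$ come from a propagator. Two metric propagators are the ends of a closed form on $[0,1]\times C_2(E)$ that satisfies the same conditions with a parameter. The same holds for two $\tau$-propagators.
\end{lemma}

\begin{proof}
Let $E_0=\{r\leq2\}$. Since $\Delta$ is invertible in $R$, the twisted homology $H_*(E_0;R)$ is concentrated in degree $0$. The K\"unneth formula over the principal ring $R$ and duality give $H^k(E_0^2,\partial(E_0^2);R)=0$ for $k\leq4$.

Choose an equivariant form $\rho$ that is $\Pi^*\varpi$ where $\max(r,r')\geq2$, and that is closed near $ST(E)$ with boundary value $\eta$. Then $d\rho$ is a smooth form on $E^2$ supported in $E_0^2$. Hence $d\rho=d\gamma$ for another such form $\gamma$. Antisymmetrise $\rho-\gamma$.

In the second statement, the maps $f$, the connections and the models can be joined in families. For the models, note that the difference of two of them has a primitive with the same behaviour outside the ball of radius $1/2$, and that this primitive can be taken to vanish on the boundary sphere when their boundary values agree. Choose $\rho$ on $[0,1]\times C_2(E)$ with the given ends, so that near $[0,1]\times ST(E)$ it is the sum of a closed form with the required boundary value and of a smooth form on $[0,1]\times E^2$. The obstruction now lies in $H^2(E_0^2,\partial(E_0^2);R)=0$.
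\end{proof}

\subsection{Definition of the series}

Let $L\cup J$ be a based link outside the end of $E$, with chosen closed lifts of its components to $\tilde E$. Let $\Gamma$ be a Jacobi diagram on $L\cup J$. \emph{Looped edges and components without univalent vertices are allowed.} Let $C(\Gamma)$ be its space of configurations in $E$, oriented by the half-edges of $\Gamma$ as in \cite[Section 4]{Lsurv}.

Lift the univalent vertices to the chosen lifts and the trivalent ones arbitrarily. Pull back $\kappa$ for each looped edge and $\omega$ for each other edge, multiply these forms, and use their coefficients as beads. By the holonomy relation, this gives a well-defined form $\omega_\Gamma$ on $C(\Gamma)$ with values in $\CA(L\cup J)$. Set
$$Z(E,L\cup J;\omega)=\sum_\Gamma\frac1{\sharp\mathrm{Aut}\,\Gamma}\int_{C(\Gamma)}\omega_\Gamma.$$
The forms extend to the Fulton--MacPherson compactification, so the integrals converge by the next lemma. The series is group-like by Fubini's theorem.

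Say that $\omega$ is \emph{tame beyond} $r_0\geq1/2$ if
\begin{itemize}
\item[(a)] where $r,r'\geq r_0$, the contractions of $\omega$ and $\kappa$ with the generator of simultaneous vertical translations vanish;
\item[(b)] where $r'\geq\max(r_0,r+2\varepsilon)$, $\omega$ is divisible by $d\arg w'$.
\end{itemize}
Every propagator is tame beyond $2$.

\begin{lemma}\label{lemend}
Let $\Gamma$ have $k$ vertices, and let its edges carry forms that are tame beyond $r_0$. Then $\omega_\Gamma$ vanishes wherever some vertex has $r>r_0+2k\varepsilon$. For a family as in Lemma~\ref{lemexist}, $\omega_\Gamma$ restricts to zero on the hypersurface where the maximum of $r$ over the vertices is a given large number.
\end{lemma}

\begin{proof}
Let $I$ be the set of vertices that can be reached from a vertex with maximal $r$ by steps that change $r$ by less than $2\varepsilon$. They are trivalent and have $r>r_0$. An edge inside $I$ provides a $2$-form on the configuration space of $I$, and an edge leaving $I$ provides a $1$-form on it, by (b). So $\omega_\Gamma$ is divisible by a form of degree $3\sharp I$ on this space of dimension $3\sharp I$. This form is annihilated by a nonvanishing vector field, hence it is zero.

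In a family, one edge provides the differential of the parameter. It still satisfies (a), so at most one of the above degrees is lost. The hypersurface is invariant under vertical translation of $I$ and has one dimension less, and the same argument applies.
\end{proof}

Assume now that $L$ is empty, or that $E=V$ and $L$ is framed with an equivariant linking matrix $W$ invertible over $R$. The integral of $\omega$ over $L_i\times L_j$ is $W_{ij}$ for $i\neq j$. For $i=j$, Stokes' theorem shows that it differs from $W_{ii}$ by an integral of $\eta$, which is real. There are therefore unique real numbers $u_i$ such that the series $\check Z$, obtained from $Z$ by inserting $\nu\exp(u_i\ch)$ in each $L_i$, is $W$-Gaussian. Set
$$\Xi(E,L,J;\omega)=\int_W\check Z(E,L\cup J;\omega).$$
When $L$ is empty, this is $Z(E,J;\omega)$ without base points. We write $\doteq$ for equality up to a factor $\exp(u\xi)$ and insertions of $\exp(u'\ch)$ in components of $J$, with $u$ and $u'$ real.

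\subsection{Proof of invariance}

We use here that $\alpha$ is a multiple of $\ch$, which is proved independently in Subsection~\ref{subanom}. A link of $V$ is \emph{balanced} if the curve described in $S^2$ by the unit tangent vectors of each component is zero as a $1$-chain.

\begin{proposition}\label{propinv}
{\rm(1)} For metric propagators, $\Xi(E,L,J;\omega)$ is independent of $\omega$ and invariant under isotopy, up to $\doteq$.

{\rm(2)} For $\tau$-propagators with a fixed $\tau$, $Z(E,\emptyset;\omega)$ is independent of $\omega$.

{\rm(3)} Let $\tau$ be the standard trivialisation of $V$ and let $L\cup J$ be balanced. Then $\Xi(V,L,J;\omega)$ and the $u_i$ are independent of the $\tau$-propagator $\omega$. They are invariant under the isotopies that move the curves of unit tangent vectors by an isotopy of $S^2$.
\end{proposition}

\begin{proof}
Join the data by a family with parameter $v\in[0,1]$, and apply Stokes' theorem on the compactified configuration spaces, truncated at a large value of $r$. By Lemma~\ref{lemend}, the truncation does not contribute.

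Consider the face where a set $I$ of vertices collide. Expand the form of each non-looped edge inside $I$ as $\eta+\kappa$. For a given term, let $G$ be the graph with vertex set $I$ formed by the edges that carry $\eta$. Only these edges depend on the infinitesimal configuration of $I$. The usual arguments \cite{Ko,BT,Lbook} apply to $G$ as follows.
\begin{itemize}
\item If $G$ is disconnected and $I$ is not a pair of univalent vertices, translate one component of $G$, along the link if $I$ meets it. The integrand is pulled back from the quotient by this flow, so it vanishes.
\item If $\sharp I\geq3$ and a trivalent vertex of $\Gamma$ has valency one in $G$, slide it along its edge, with the same conclusion.
\item If a trivalent vertex $x$ has valency two in $G$, with neighbours $x_1$ and $x_2$, the involution $x\mapsto x_1+x_2-x$ preserves the integrand, because $\eta$ is odd. It reverses the orientation, so the integral vanishes.
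\item Suppose that $I$ is a pair, and that $G$ is a single edge with a trivalent end or consists of two isolated univalent vertices. Integration along the fibre gives the integral of the graph where $I$ is contracted to a point, the edges carrying $\kappa$ becoming loops. All three resolutions of this point occur, since loops are allowed, and they cancel by IHX or STU.
\end{itemize}
In the remaining \emph{anomalous} terms, $G$ is a whole component of $\Gamma$, and it is unbeaded.

The other faces are those where a univalent vertex reaches a base point, from one side or the other. For the $j$-th component they give $\beta_j(D_j)$, where $D_j$ is the series of integrals with one leg at the base point. For dimension reasons, the component of the graph containing this leg provides $dv$, and the other components give their usual integrands. So $D_j$ is tangent to $Z$. Altogether,
$$\frac{dZ}{dv}=\Big(\mathfrak b+\sum_j\mathfrak a_j\#_j\Big)Z+\sum_j\beta_j(D_j),$$
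where $\mathfrak b$ and $\mathfrak a_j$ are the anomalous integrals of connected graphs, over $E$ and over the $j$-th component.

In case (1), integration over infinitesimal configurations commutes with the Chern--Weil map. So $\mathfrak b$ is the integral of a characteristic form of degree $4$, which is a universal series times the first Pontrjagin form. A family joining two trivialisations shows that this series is a multiple of $\xi$, by the definition of $\xi$. Similarly, $\mathfrak a_j$ is the integral along the tangent section of the Chern--Weil image of an equivariant $2$-form on the sphere of directions of a line. Its integral over $S^2$ is $\alpha$, by definition. This form is equivariantly closed by the above cancellations. (When an STU triple involves disconnected graphs, its faces vanish, because the two parts can be dilated separately.) It is therefore $\alpha$ times the equivariant extension of $\omega_{S^2}$. Thus $\mathfrak b\in\RR\xi$ and $\mathfrak a_j\in\RR\ch$.

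In cases (2) and (3), the integrand of $\mathfrak b$ has no component along $E$, so $\mathfrak b=0$. The term $\mathfrak a_j$ is the integral of a $1$-form on $S^2$ over the curve of unit tangent vectors, so $\mathfrak a_j=0$.

In all cases, the $\mathfrak a_j$ for the components of $L$ are compensated by the variation of the $u_j$. The terms $\beta_j(D_j)$ disappear from $\Xi$, by Lemma~\ref{lemparts} for $L$, and by closing the intervals for $J$.
\end{proof}

Let $\omega_1,\dots,\omega_{3m}$ be $\tau$-propagators with the same $f$. Define the \emph{polarised} series, in degrees $\leq m$, by averaging over the injections $i$ of the set of edges into $\{1,\dots,3m\}$, the edge $e$ carrying $\omega_{i(e)}$. Affine combinations of the $\omega_i$ are $\tau$-propagators. Hence a linear function of $Z_{\leq m}$ that is constant on $\tau$-propagators takes the same value on the polarised series. To see this, apply it to $\sum x_i\omega_i$, make the identity homogeneous of degree $3m$ with powers of $\sum x_i$, and take the coefficient of $x_1\cdots x_{3m}$.

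\subsection{Comparison with Lescop's definition}

We use the equivalent definition of $\tilde z$ by differential forms given in \cite{L3}, where the chains of \cite{L1} are replaced by closed forms with the dual boundary conditions. For $i\leq3n$, let $\varpi_i$ be a volume-one form on $S^2$ concentrated near an almost horizontal direction. Let $\gamma_i$ be a volume-one form in the variable $w$, concentrated near a point of the unit circle. Let $\omega_i$ be a closed equivariant form with coefficients in $\delta^{-1}\Lambda$, equal to $\Pi^*\varpi_i$ where $\max(r,r')\ge2$, and to $\tau^*\varpi_i+j\gamma_i$ on $ST(E)$. Here $j$ is $J_\Delta=t\Delta'/\Delta$, up to a sign that plays no role. Then $\tilde z_n(K)-\frac{p_1(\tau)}4\xi_n$ is the polarised sum of the integrals, over $\{r\leq4\}$, of the connected graphs of degree $n$ \emph{without loops}. The result does not depend on the choices \cite{L1,L3}.

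\begin{proposition}\label{propcomp}
If $\varepsilon<\frac1{20n}$ and $\omega$ is a $\tau$-propagator on $E=V_L$, then $\tilde z_n(K)-\frac{p_1(\tau)}4\xi_n$ is the degree $n$ part of $\log Z(E,\emptyset;\omega)$.
\end{proposition}

\begin{proof}
The sum over the orientations of the edges antisymmetrises the $\omega_i$, and turns them into $\tau$-propagators. By Lemma~\ref{lemend}, Proposition~\ref{propinv}(2) and polarisation, the statement holds if the graphs with loops are added to the sum. It suffices to find forms $\omega_i$ for which these graphs do not contribute.

Perform the construction of Lemma~\ref{lemexist} for $\varpi_i$, with $1/2$ in place of $2$ and without antisymmetrising. The coefficients can be taken in $\delta^{-1}\Lambda$, because $\delta$ annihilates $H_3(E^2;\Lambda)$ by the K\"unneth formula. The resulting $\kappa$ is closed and supported in $\{r\leq1/2\}$. The group $H^2_c(E;\RR)$ is generated by $\gamma_i$, and also by a similar form concentrated near $|w|=0.3$. Therefore $\kappa=j'\gamma_i+d\zeta$, where $\zeta$ is supported in $\{r\leq3/2\}$ and is pulled back from the $w$-plane on $\{r\geq1/2\}$. The second part of the proof of Lemma~\ref{lemexist} shows that the class of $\kappa$ with compact supports does not depend on the form, so $j'=j$.

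Subtract $\frac12d(\varphi\,(\zeta+\zeta'))$, where $\varphi$ is $1$ near the diagonal of $\tilde E^2$, is supported within distance $\varepsilon$ of it, and is invariant under vertical translations on the end. We get a form $\omega_i$ with the required boundary conditions that is tame beyond $1/2$. The vertex of a loop must lie in the support of some $\gamma_i$, where $r>1/2+4n\varepsilon$. By Lemma~\ref{lemend}, the graphs with loops do not contribute.
\end{proof}

\begin{remark}\label{remloop}
In Proposition~\ref{propinv}, the collapse of a double edge with one edge carrying $\kappa$ is compensated by a graph with a loop, as in \cite{CS}. In \cite[Section 2.6]{L1}, such faces are paired by reversing both edges. With our signs, the two paired terms are equal rather than opposite, because $\bar\kappa=-\kappa$. A reader who shares this concern should understand $\tilde z$ as computed with forms that are tame beyond $1/2$, or equivalently with arbitrary forms and with loops allowed. Its invariance is then part of what we prove.
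\end{remark}

\section{Links in the solid torus}\label{sectorus}

\subsection{The vanishing of the anomaly}\label{subanom}

\begin{lemma}\label{lemgauss}
Let $\ell_1,\dots,\ell_e$ be linear forms on $\CC^q$ with real coefficients and no common nonzero root, where $e>q$. Then the integral along $\CC^q$ of the form
$$H=\bigwedge_{j=1}^e\exp(-s_j^2|\ell_j|^2)\,d(s_j\ell_j)\wedge d(s_j\bar\ell_j)$$
on $]0,\infty[^e\times\CC^q$ is the zero form on $]0,\infty[^e$.
\end{lemma}

\begin{proof}
View the $\ell_j$ as real column vectors. The matrix $Q=\sum s_j^2\ell_j\ell_j^T$ is positive definite. Set $A=\frac12Q^{-1}dQ$ and $Dw=dw+Aw$. Since $QA=A^TQ=\frac12dQ$,
\begin{align*}
\sum_jd(s_j\ell_j)\wedge d(s_j\bar\ell_j)&=dw^TQ\,d\bar w+\tfrac12w^TdQ\,d\bar w+\tfrac12dw^TdQ\,\bar w\\
&=(Dw)^TQ\,D\bar w-w^TQA^2\bar w.
\end{align*}
Up to a constant, $H$ is $\exp(-w^TQ\bar w)$ times the $e$-th power of this form. Its part of top degree along $\CC^q$ is thus a constant multiple of
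$$\det Q\,\exp(-w^TQ\bar w)\,(w^TQA^2\bar w)^{e-q}\,d\mathrm{vol}.$$
The entries of $A^2$ are commuting nilpotent elements, so
$$\int_{\CC^q}\det Q\,\exp\big(-w^TQ(1+xA^2)\bar w\big)\,d\mathrm{vol}=\frac{\pi^q}{\det(1+xA^2)}.$$
Now $A$ is a matrix of $1$-forms, so $\tr A^{2k}=0$ for $k\geq1$, by cyclicity. Hence $\det(1+xA^2)=1$, and the coefficient of $x^{e-q}$ is zero.
\end{proof}

\begin{proof}[Proof that $\alpha_n=0$ for $n>1$]
By a result of Poirier \cite{Po}, \cite[Section 7]{Lsurv}, $\alpha_n$ is a linear combination of diagrams whose coefficients are the following integrals $I(\Gamma)$. Let $\Gamma$ be a connected diagram of degree $n$ without loops on two vertical lines. The first line is the axis, and the second one is allowed to move. Then $I(\Gamma)$ is the integral of the product of the forms $\omega_{S^2}$ of the edges, over the configurations modulo vertical translations and dilations. It vanishes if one line carries no vertex, so we assume that both do.

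If $\Gamma$ has $k$ trivalent vertices, it has $e=k+n$ edges. The horizontal positions of the trivalent vertices and of the second line form a vector $w\in\CC^{k+1}$. Use translations and dilations to normalise the heights, which then range over an open subset $\mathcal C$ of a sphere. Up to sets of measure zero, the domain of integration is $\CC^{k+1}\times\mathcal C$. The $j$-th edge is a vector $(\ell_j(w),h_j)$, where $h_j$ is a function on $\mathcal C$. The $\ell_j$ have real coefficients, and they have no common nonzero root since $\Gamma$ is connected.

The form $\omega_{S^2}$ is the integral along the rays of $\pi^{-3/2}e^{-|x|^2}d^3x$. Multiplying the $j$-th edge by $s_j>0$, we find that $I(\Gamma)$ is a constant times
$$\int_{]0,\infty[^e\times\CC^{k+1}\times\mathcal C}H\wedge\bigwedge_j\exp(-s_j^2h_j^2)\,d(s_jh_j).$$
This integral converges absolutely, because the original one does. Integrate along $\CC^{k+1}$ first. Since $e-(k+1)=n-1>0$, Lemma~\ref{lemgauss} gives $I(\Gamma)=0$.
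\end{proof}

By Poirier's theorem, the last assertion of Theorem~\ref{thmanom} follows. We need the version for tangles.

Let $T\subset\CC\times\RR$ be a long tangle, vertical outside a compact set, with the same oriented planar configuration at the top and at the bottom. Let $Z_{CS}(T)$ be the series of its configuration space integrals for $\omega_{S^2}$. According to \cite{Po} and \cite{Lbook}, these integrals converge absolutely, and $Z_{CS}(T)=g_1Z_P(T)g_1^{-1}$ up to insertions of real powers of $\exp\alpha$. Here $g_1$ is a group-like holonomy, and $Z_P$ is Poirier's monoidal functor on q-tangles. This functor is compatible with the deletion and duplication of strands, and its value on a crossing is given by the above integrals $I(\Gamma)$. Since only the chord contributes, $Z_P$ is the Le--Murakami functor of some associator. By \cite[Theorems 7 and 8]{LM}, it is conjugate to $Z_K$ by a twist. The twist can be chosen group-like: at each step of the induction of \cite{LM} the cocycle to be killed is primitive, the coboundary preserves the number of components of symmetrised diagrams, and one twists by the exponential of a primitive element. Consequently, for some group-like $g$,
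\begin{equation}\label{eqconj}
\cl Z_{CS}(T)=\cl\big(gZ_K(T)g^{-1}\big)\quad\text{up to insertions of real powers of }\exp\ch.
\end{equation}

\subsection{The computation in the solid torus}

\begin{proposition}\label{proptorus}
Let $L\cup J\subset V$ be the closure of a tangle $T$ without closed components, with base points on the cut. For a metric propagator $\omega$,
$$\Xi(V,L,J;\omega)\doteq\int_W\nu^L\#\cl Z_K(T).$$
\end{proposition}

\begin{proof}
\emph{First step: choice of a representative.} Represent $T$ by a long tangle made of segments parallel to the axes, with rounded corners. The unit tangent vectors of a component of the closure describe a cycle in the $1$-skeleton of the octahedron. Each component has upward and downward segments. Inserting in one of them a small step with successive directions $\pm e_1,\pm e_2$, in either order, adds the boundary of any chosen face with any chosen sign. Steps in a single horizontal direction add nothing, and they compensate the shift. So we may assume that the closure is balanced.

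Let $h(w,z)=(\epsilon_1w,\epsilon_1\epsilon_2z)$, with $\epsilon_1,\epsilon_2$ small. Close $hT$ in $V$, with the cut at $z=1/2$. Take the standard $\tau$ and $f=z$. The formula for $\Pi$ now makes sense for all pairs. It vanishes only on the diagonal, and it gives $x'-x$ when $|w|,|w'|\leq1/8$. So every $\Pi^*\varpi$ is a $\tau$-propagator, with $\kappa=0$. By Proposition~\ref{propinv}(3), the linear map $\Phi\colon Z\mapsto\int_W\check Z$ and its value $\Xi_0$ on the series of the closure of $hT$ are independent of $h$ and $\varpi$. We shall prove that
\begin{equation}\label{eqphi}
\Phi(\cl Z_{CS}(T))=\Xi_0.
\end{equation}
Fix a bound $m$ on the degree of the diagrams. It suffices to prove \eqref{eqphi} in degrees $\leq m/4$.

\emph{Second step: generic configurations stay near the axis.} Let $X\in(S^2)^{3m}$ have no vertical entry. A \emph{solution for $X$} is a configuration in $\CC\times\RR$ of a diagram on $hT$ of degree $\leq m$, with injectively labelled edges, where the edge labelled $i$ has direction $\pm h(X_i)$. Directions are measured either by $x'-x$ or by $\Pi$. In the second case we require $|w|\leq2+4m\varepsilon$, as Lemma~\ref{lemend} allows.

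We claim that, for almost every $X$ and for any $\epsilon_2$, all the solutions for points near $X$ lie in $\{|w|<1/8\}$ when $\epsilon_1$ is small. Otherwise, take a sequence of counterexamples with $\epsilon_1\to0$ and with directions converging to $X$. In the first case, dilate them so that $\max|w|=1$. After extraction, the horizontal coordinates converge, and those of the univalent vertices tend to $0$. Let $I$ be a component of the subgraph spanned by the vertices with nonzero limits. The slopes of the edges are bounded. So, up to vertical translations, a subsequence of the configurations of $I$ converges in the Fulton--MacPherson space of $\CC^*\times\RR$. The limit determines $\pm X_i$ for each edge inside $I$, and the horizontal direction of $\pm X_i$ for each edge leaving $I$. These $3\sharp I$ coordinates of $X$ thus lie in the image of a smooth map from a manifold with corners of dimension $3\sharp I-1$. This image has measure zero. It is independent of $\epsilon_2$, since $\Pi$ commutes with vertical dilations. The claim follows.

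\emph{Third step: comparison of the integrands.} Take such an $X$. Take odd volume-one forms $\varpi_i$ on $S^2$ supported very near $\pm X_i$, and consider the polarised series in $V$ for the $\Pi^*h_*\varpi_i$. For $\epsilon_2$ small, the edges are so nearly horizontal that each component of a contributing configuration lifts to $\CC\times\RR$, with vertical extent less than $1/8$. By the second step, for $\epsilon_1$ small, it lies in the region where $\Pi=x'-x$. The same is true of the configurations that contribute to the polarised version of $Z_{CS}(hT)$. In both series, the integrand vanishes unless every component of the graph has a vertex on the non-vertical part of $hT$, since otherwise this component could be translated vertically. So everything takes place in $\{|z|<1/4\}$, and the first series is the image of the second one under $\cl$.

The polarised version of $Z_{CS}(hT)$ is the integral against $\varpi_1\times\dots\times\varpi_{3m}$ of an integrable function $n_T$ on $(S^2)^{3m}$. This function is the signed count of the configurations on $T$ with prescribed edge directions, and it is independent of $h$. By polarisation, $\int\Phi(\cl n_T)\,\varpi_1\times\dots\times\varpi_{3m}=\Xi_0$ for all such forms. Thus $\Phi(\cl n_T)=\Xi_0$ almost everywhere near $X$, hence almost everywhere. Integration against the homogeneous forms gives \eqref{eqphi}.

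\emph{Fourth step: removing the conjugation.} Write $g=\exp p$ in \eqref{eqconj}, where $p$ is a series of connected diagrams. The derivative of $\nu^L\#\cl(g^vZ_K(T)g^{-v})$ with respect to $v$ is the difference between the insertions of $p$ on the two sides of the cut. Move the legs of $p$ across the cut one at a time, and use the holonomy relation. The difference becomes a sum of terms $\beta_i(D)$, with $D$ tangent to the series. Such terms do not change the covariance, and they have zero integral by Lemma~\ref{lemparts}. So we may replace $g$ by $1$, and Proposition~\ref{propinv}(1) concludes the proof.
\end{proof}

\section{The surgery formula}\label{secsurg}

\subsection{On necks and solid tori}

A \emph{neck} is $(\RR/\ZZ)^2\times\RR$, with coordinates $(a,b,s)$, with its flat metric, and oriented by $ds\wedge db\wedge da$. On the neck blown up at the origin, there is a closed $2$-form that equals $\omega_{S^2}$ near the boundary sphere and $\pm\frac12db\wedge da$ for $\pm s\geq1$. Indeed, the only obstruction is the total flux $\frac12+\frac12-1=0$. By averaging, we make this form odd and invariant under $(a,b)\mapsto(b,-a)$. Let $\omega_0$ be its pull-back by $(x,x')\mapsto x'-x$, and set
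$$\omega_T=\omega_0+\tfrac12(db+db')\wedge(da'-da).$$
This form is closed and antisymmetric, and its boundary value is the flat angular form. Its contraction with $\partial_s+\partial_{s'}$ vanishes, and
\begin{equation}\label{eqfar}
\omega_T=(da-da')\wedge db'\qquad\text{when }s'\geq s+1.
\end{equation}
Let $\omega_T^*$ be the same form in the coordinates $(a^*,b^*)=(b,-a)$. Expanding gives
\begin{equation}\label{eqswap}
\omega_T^*=\omega_T-da\wedge db'-db\wedge da'.
\end{equation}

Let $B$ be the open solid torus obtained by filling $\{s\geq-2\}$ so that the $b$-circles bound discs. The form $da$ extends to $B$. Extend $s$ by $-2$ on the filling. Fix a metric connection on $B$ that is the flat one on the neck. Fix a real closed antisymmetric form $\omega_B$ on $C_2(B)$ whose boundary value is the angular form, and which is given by $\omega_T$ and \eqref{eqfar} whenever $\max(s,s')\geq0$. It exists as in Lemma~\ref{lemexist}, because the real cohomology of a solid torus relative to its boundary vanishes in degrees $0$ and $1$.

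Define a series $S(x)$ of unbeaded diagrams with free legs labelled $x$ as we defined $Z$, with the following rules. The trivalent vertices move in $B$, an edge between them carries $\omega_B$, and an $x$-leg carries the $1$-form $da$ of the adjacent vertex. Edges between two free legs are excluded. Define $S^\bullet(x)$ in the same way, allowing also univalent vertices on the based core of $B$. Convergence will be seen in the proof of Proposition~\ref{propglue}. Both series are group-like, and \emph{they do not depend on any link}.

\subsection{Adapted propagators}

Let $L\cup J\subset V$ be as before. Identify disjoint tubular neighbourhoods $B_i$ of the $L_i$ with $\{s\leq l\}\subset B$, so that the $a$-circles give the framing. We read equivariant forms on the chosen lifts of the $B_i$.

\begin{lemma}\label{lemadapt}
There are a metric propagator $\omega$ on $V$, and closed twisted forms $\mu_i$ and $\phi_i$ of degrees $1$ and $2$ on the complement of $\{s<0\}\subset B_i$, such that
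\begin{align}
\omega&=\delta_{ij}\omega_B+W_{ij}\,da\wedge da'&&\text{on }B_i\times B_j,\label{eqA}\\
\omega&=da\wedge\mu_i'+\phi_i'&&\text{for }x\in B_i,\ s\leq l-1,\ x'\notin B_i.\label{eqB}
\end{align}
On the part $\{0\le s\le l\}$ of $B_j$, we have $\mu_i=\delta_{ij}db+W_{ij}da$ and $\phi_i=-\delta_{ij}da\wedge db$. The $\mu_i$ vanish for $r\geq2$. The necks can be lengthened at will without changing the other data.
\end{lemma}

\begin{proof}
Start with $l=2$, and embed the larger tubes $\{s\leq l+5\}$. Choose $f$ constant on each of them, which is possible since $L_i$ is null-homotopic. Extend their connections to $V$. In the proof of Lemma~\ref{lemexist}, choose $\rho$ antisymmetric and such that, for $x$ in the $i$-th tube with $s\leq l+1$,
$$\rho=\varphi_1(s')\,\omega_B+\varphi_2(r')\,\Pi^*\varpi.$$
Here $\varphi_1$ is supported in the $i$-th tube and equals $1$ for $s'\leq l+3$, while $\varphi_2$ is supported in $\{r'\ge1\}$ and equals $1$ for $r'\geq2$. The second term does not depend on $x$. By \eqref{eqfar}, $d\rho$ has the form $da\wedge\gamma_1'+\gamma_2'$ for such $x$, where $\gamma_1$ and $\gamma_2$ are forms on $V$.

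Write each tube as a product of a disc and a circle, with coordinates $(\zeta,a)$. Let $\varphi(s)$ increase from $0$ for $s\leq l$ to $1$ for $s\geq l+1$. For $|u|\le1/2$, set
$$g_u(\zeta,a)=\big(\varphi\,\zeta,\ a+(1-\varphi)u\big)$$
in the tubes, and extend $g_u$ by the identity. The chain map $\av=\int_{-1/2}^{1/2}g_u^*\,du$ fixes $1$ and $da$ in the tubes. Any form in its image is a constant combination of $1$ and $da$ on each $B_i$.

It follows that $\av\otimes\av$ fixes $d\rho$. If $d\rho=d\gamma$ with $\gamma$ antisymmetric, then $\omega=\rho-(\av\otimes\av)\gamma$ is a propagator. It satisfies \eqref{eqA} and \eqref{eqB} for some constants $W_{ij}$, and these formulae give the stated values of $\mu_i$ and $\phi_i$. Integration over products of $a$-circles shows that the $W_{ij}$ are the equivariant linking numbers. Finally, the formulae are invariant under translation along the necks, so they still define a propagator when the necks are lengthened.
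\end{proof}

Let $Y$ be the complement in $V$ of the parts $\{s<0\}$ of the $B_i$. The manifold $V_L$ is obtained by replacing each $B_i$ by another copy $B_i^*$ of $\{s\le l\}\subset B$, with coordinates $(a^*,b^*,s)$ and with its form $\omega_B^*$.

\begin{lemma}\label{lemsurg}
The form $\omega^*=\omega-\sum_{j,k}(W^{-1})_{jk}\,\bar\mu_j\wedge\mu_k'$ on $C_2(Y)$ extends to a metric propagator of $V_L$ such that
\begin{align*}
\omega^*&=\delta_{ij}\omega_B^*-(W^{-1})_{ij}\,da^*\wedge da^{*\prime}&&\text{on }B_i^*\times B_j^*,\\
\omega^*&=-\textstyle\sum_k(W^{-1})_{ik}\,da^*\wedge\mu_k'+\phi_i'&&\text{for }x\in B_i^*,\ s\leq l-1,\ x'\in Y\setminus B_i^*.
\end{align*}
\end{lemma}

\begin{proof}
On the $i$-th neck, $\bar\mu_j=\delta_{ij}db+W_{ij}da$. For $x$ in this neck, the subtracted term is therefore
$$da\wedge\mu_i'+\sum_k(W^{-1})_{ik}\,db\wedge\mu_k'.$$
With \eqref{eqB}, this gives the second formula. If moreover $x'$ is in the $j$-th neck, the subtracted term is
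$$W_{ij}\,da\wedge da'+\delta_{ij}(da\wedge db'+db\wedge da')+(W^{-1})_{ij}\,db\wedge db'.$$
With \eqref{eqA} and \eqref{eqswap}, this gives the first formula. Both formulae make sense over the new solid tori, and they agree on their common domain by \eqref{eqfar}. The resulting form is closed, it is antisymmetric because $W$ is Hermitian, and it is unchanged where $\max(r,r')\geq2$.
\end{proof}

\subsection{Cutting the configurations}

Prolong the necks of $Y$ to $s=-\infty$, and extend $\omega$ and the $\mu_i$ by the same formulae. Let $O$ be the series of diagrams on $J$ with free legs $y_i$ defined on this manifold as follows: the edges carry $\omega$ (or $\kappa$ for loops), a $y_i$-leg carries the form $\mu_i$ of the adjacent vertex, and struts are excluded. It is group-like.

\begin{proposition}\label{propglue}
In any given degree, when the necks are long enough,
\begin{align}
Z(V,L\cup J;\omega)&=\Big\langle\bigsqcup_iS^\bullet(x_i),\ e^{W/2}\sqcup O\Big\rangle,\label{eqglue1}\\
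Z(V_L,J;\omega^*)&=\Big\langle\bigsqcup_iS(y_i)\sqcup O\Big\rangle_W.\label{eqglue2}
\end{align}
The first bracket glues all the $x_i$-legs to all the $y_i$-legs, in all possible ways.
\end{proposition}

\begin{proof}
Consider a configuration of $k$ vertices, with $l>k+1$. Call a vertex of $B_i$ \emph{inner} if it has $s\leq0$, or if its value of $s$ is linked to $0$ by a chain of values of $s$ at vertices of $B_i$, with steps at most $1$. Call a vertex \emph{outer} if it is outside the $B_i$, or if its value of $s$ is linked to $l$ in the same way. No vertex is both.

If some vertex is neither, it belongs to a cluster in a neck, at distance more than $1$ from the other vertices and from $\{0,l\}$. Consider the vector field that translates this cluster along the neck. It annihilates the forms of the edges inside the cluster, by \eqref{eqA}. It annihilates those of the edges leaving it, by \eqref{eqfar}, \eqref{eqA} and \eqref{eqB}. So the integrand vanishes. For the same reason, the integrands of $S$ and $S^\bullet$ vanish unless all the vertices are inner, and that of $O$ vanishes unless all the vertices are outer. With Lemma~\ref{lemend}, this proves their convergence.

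Now fix the set of outer vertices and the set of inner vertices of each $B_i$. The corresponding set of configurations is the product of the sets of configurations of these parts. An edge from an inner vertex of $B_i$ to an outer vertex carries $da\wedge\mu_i'+\phi_i'$. An edge between inner vertices carries \eqref{eqA}. Expand the product of these sums. The dimension of the factor attached to $B_i$ is the number of half-edges at its vertices. Each term provides one degree on this factor per half-edge, except $\phi_i'$, which provides none. So the terms containing some $\phi_i'$ do not contribute.

Each remaining term is a product of integrands of $S^\bullet$ and $O$. An edge carrying $da\wedge\mu_i'$ glues an $x_i$-leg to a $y_i$-leg of $O$, and an edge carrying $W_{ij}\,da\wedge da'$ glues two $x$-legs to a strut. No sign appears, since the coordinates and the $1$-forms are both ordered by the half-edges. Summing over the graphs with their symmetry factors amounts to summing over all the gluings. This gives \eqref{eqglue1}.

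The same argument applies to $\omega^*$, by Lemma~\ref{lemsurg}. This time we also expand $\omega^*$ on the edges and loops at outer vertices. Apart from $\omega_B^*$ and $\omega$, every contributing term is $-(W^{-1})_{ij}$ times a product of two $1$-forms, each of which is the form of a leg of $S$ or of $O$. This gives \eqref{eqglue2}.
\end{proof}

\begin{lemma}\label{lemhat}
There is a strutless unbeaded series $\hat S(y)$ with constant term $1$, independent of $L\cup J$, such that, when the necks are long enough,
\begin{equation}\label{eqglue3}
\Xi(V,L,J;\omega)=\Big\langle\bigsqcup_i\hat S(y_i)\sqcup O\Big\rangle_W.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eqA}, all the $u_i$ are equal to a constant $u$, and $-u$ is the coefficient of $\ch$ in $S^\bullet$. The symmetrisation of $\nu\exp(u\ch)\#S^\bullet$ is group-like. Its only connected term without trivalent vertex is the edge from $x$ to $y$, with coefficient $\int da=1$. So it is the exponential of this edge times a series $P(x,y)$ whose components all have trivalent vertices.

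In \eqref{eqglue1}, the exponential merely keeps the legs that are not glued to $P$. Thus $\sigma\check Z$ is obtained by gluing the $x_i$-legs of $\bigsqcup_iP(x_i,y_i)$ to some of the $y_i$-legs of $e^{W/2}\sqcup O$. Apply Lemma~\ref{lemparts}(1) to the $x$-legs one after the other. Under the integral, each of them may be glued instead, with a minus sign, to the $y$-legs of its own copy of $P$. Let $\hat S$ be the result of these gluings in $P$.
\end{proof}

\subsection{Determination of the universal series}

\begin{lemma}\label{lemS}
There are real numbers $u_+$ and $u_-$ such that $S=c_\pm^{-1}\exp(u_\pm\xi)\sqcup\hat S$.
\end{lemma}

\begin{proof}
Take $L=U_\pm$ in a ball of $V$, and let $J$ be a meridian of $L$. Then $W=\pm1$. Set $t=1$ in all the beads.

There is a diffeomorphism from $V_L$ to $V$ that is the identity on the end and sends $J$ to a trivial knot. For a link in a ball, $\cl Z_K(T)$ becomes the Kontsevich integral of the link once the intervals are closed. So Proposition~\ref{proptorus}, with an empty surgery link, gives $Z(V_L,J;\omega^*)\doteq\nu$.

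The unbeaded Gaussian integral does not depend on base points, and the {\AA}rhus integral is an invariant of links in rational homology spheres that extends $Z_K$ \cite{Aa,BL}. So Proposition~\ref{proptorus} also gives $\Xi(V,L,J;\omega)\doteq c_\pm\nu$. By \eqref{eqglue2} and \eqref{eqglue3},
$$\langle S\sqcup O\rangle_W=c_\pm^{-1}\exp(u_\pm\xi)\exp(u'\ch)\#\langle\hat S\sqcup O\rangle_W.$$
The real numbers $u_\pm$ and $u'$ are determined in degree one, so this holds in all degrees. Identify unbeaded diagrams on the circle $J$ with diagrams with symmetrised legs $z$. The terms without trivalent vertices show that $u'=0$.

Set $D=S-c_\pm^{-1}\exp(u_\pm\xi)\sqcup\hat S$, so that $\langle D\sqcup O\rangle_W=0$. Assume that $D\neq0$, and let $D_0$ be its part with the fewest trivalent vertices. The part of $O$ without trivalent vertices is the exponential of the edge from $y$ to $z$, with coefficient $\int_J\mu_1=1$, and of a multiple of the edge from $z$ to $z$. The part of $\langle D\sqcup O\rangle_W$ with the fewest trivalent vertices is therefore $D_0(\mp z)$ times an exponential of the latter edge. It is not zero, and this is a contradiction.
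\end{proof}

\begin{proof}[End of the proofs of Theorems~\ref{thmmain} and~\ref{thmanom}]
Comparing the two signs in Lemma~\ref{lemS} gives $\exp((u_+-u_-)\xi)=c_+/c_-=\exp(-\theta/8)$. Hence $\xi$ is a multiple of $\theta$, and Theorem~\ref{thmanom} is proved.

Let $L$ be a surgery presentation of $K$, and let $J$ be empty. Work up to any fixed degree, with $\varepsilon$ small and with long necks. We have
$$\exp\tilde z(K)\doteq Z(V_L,\emptyset;\omega^*)\doteq c_+^{-\sigma_+}c_-^{-\sigma_-}\,\Xi(V,L,\emptyset;\omega)\doteq\Zann(K).$$
The first relation follows from Propositions~\ref{propcomp} and~\ref{propinv}. The second one follows from \eqref{eqglue2}, \eqref{eqglue3} and Lemma~\ref{lemS}. The third one is Proposition~\ref{proptorus}.

Thus $\exp\tilde z(K)=\exp(u\theta)\Zann(K)$ for some real $u$. Set $t=1$ in degree one. The left-hand side gives $\frac{\lambda(N)}2\theta$, because $\CQ(K)(1,1,1)=6\lambda(N)$ \cite{L1,L2} and $\psi(\theta)=12$. The term $\Zann_1=\Zrat_1$ gives the degree one part of the {\AA}rhus integral of $N$, which is also $\frac{\lambda(N)}2\theta$ \cite{LMO,Aa}. Hence $u=0$.
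\end{proof}

\section*{Appendix: The case of rational homology spheres}

We prove Theorem~\ref{thmkkt}. Let $N$ be obtained by surgery on a framed link $L$ in the unit ball of $\RR^3$, with linking matrix $W$. Let $E$ be $\RR^3$ or $\RR^3_L$. Fix a smooth map $g\colon E\to\RR^3$ that is zero on the (surgered) unit ball, is the identity for $|x|\geq2$, and has norm at most $2$ in between. Use real coefficients, and require a propagator to be the pull-back of $\omega_{S^2}$ by the direction of $g(x')-g(x)$ when $\max(|x|,|x'|)\geq3$. Antisymmetry now forces $\kappa=0$.

These forms have the behaviour at infinity required in \cite{Lconst,Lbook}, where it is shown that the integrals converge and that the faces at infinity do not contribute. This replaces Lemma~\ref{lemend}. Lemma~\ref{lemexist} holds because the cohomology of a rational homology ball relative to its boundary is concentrated in degree $3$. So Proposition~\ref{propinv}(1) holds too. Taking the flat connection of a trivialisation, we see that $Z(\RR^3_L,\emptyset;\omega^*)\doteq Z_{KKT}(N)$ for every metric propagator $\omega^*$. By Theorem~\ref{thmanom}, and since the unbeaded Gaussian integral does not depend on base points,
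$$\Xi(\RR^3,L,\emptyset;\omega)\doteq\int_W\nu^L\#Z_K(L).$$

The map $g$ is constant near $L$, as $f$ was. Hence Lemmas~\ref{lemadapt}, \ref{lemsurg}, \ref{lemhat} and Proposition~\ref{propglue} hold with the same proofs, and with the same series $S$ and $\hat S$. Lemma~\ref{lemS} gives
$$Z_{KKT}(N)\doteq c_+^{-\sigma_+}c_-^{-\sigma_-}\int_W\nu^L\#Z_K(L).$$
The right-hand side is the {\AA}rhus integral of $N$. Both sides have degree one part $\frac{\lambda(N)}2\theta$ \cite{KT,Lsplit}, so they are equal.\qed

\end{document}
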